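\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\bK}{\mathbf K}
\newcommand{\tU}{\widetilde U}
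\newcommand{\pt}{\mathrm{pt}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Mat}{\operatorname{Mat}}

\title{Nontrivial quantum cellular automata\\ in infinitely many dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the group $Q_d$ of quantum cellular automata on $\Z^d$ with finite-dimensional sites, modulo ancillas and finite-depth circuits.
We show that $Q_d\ne0$ for infinitely many $d$, and we bound the gaps between these dimensions.
The proof twists a \emph{reference system} built from Clifford algebras by iterated Pontryagin squares, and computes a \emph{comparison scalar} for the twist on a cyclic covering.
These scalars have unbounded order, which would be impossible if $Q_d$ vanished for all large $d$.
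\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, an algebra is a unital $*$-algebra over $\C$, homomorphisms preserve the unit and the involution, and tensor products are algebraic.
Matrix algebras are finite-dimensional.
A metric space is a closed subset of some $\R^n$ with the $\ell^1$-metric, and $W^{+r}$ is the $r$-neighborhood of a subset $W$.
We write $[a,b]=aba^{-1}b^{-1}$.

A quantum cellular automaton (QCA) is an automorphism of a lattice of matrix algebras that moves local operators by a bounded distance.
Up to circuits, QCA were classified in dimension one in \cite{GNVW} and in dimension two in \cite{FH}; in both cases only shifts remain.
A three-dimensional candidate for a nontrivial QCA was proposed in \cite{HFH}, and nontriviality in dimension three was recently proved in \cite{Yang,KLH}.
In higher dimensions, Clifford QCA were classified up to Clifford circuits in \cite{HaahClifford}, and many further candidates were constructed in \cite{ChenHsin,FHH,Sun}.

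The present paper concerns large dimensions.
The proofs in \cite{Yang,KLH} rest on the classification theorems in dimensions one and two, and the higher-dimensional groups are described as unknown in \cite{KLH}.
These results leave open the possibility that every QCA is trivial once the dimension is large enough.
We rule this out.

The question is motivated by the theory of invertible phases of matter.
Fidkowski, Haah and Hastings \cite{FHH} attach QCA to Stiefel--Whitney numbers, and conjecture that such a QCA is nontrivial exactly when the number is nonzero on some orientable manifold.
Their conjecture predicts nontrivial QCA in infinitely many dimensions.
We prove this prediction unconditionally, but not the conjecture itself.

Our method has a formal resemblance to Kawasumi's classification of weakly pointed supercategories \cite{Kawasumi}.
There a reference object built from Clifford algebras is twisted by a $\Z/2$-valued $2$-cocycle $\nu$ and a cochain $\omega$ with $\delta\omega=(-1)^{\nu\smile\nu}$.
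Obstructions are read off as scalars acting on one-dimensional comparison spaces, and are evaluated on cyclic groups.
We work on a lattice, with operations of arbitrarily large order rather than the cup square.

Several ingredients are borrowed.
The reference system is the fermion encoding of \cite{BK}, and its twists are higher-degree versions of the Chern--Simons automata of \cite{Pumping,FHH}.
The homology theory of Section~\ref{sec:k-theory} is due to \cite{JY,Ludewig}, following \cite{PW}.
The charges of Section~\ref{sec:charges} are a form of the anomaly index of \cite{ElseNayak}.
Traces of symmetries were used as invariants in \cite{Gong}, and permutations of copies in \cite{Yang,JST}.
The argument by contradiction is modeled on Serre's theorem on infinitely many nonzero homotopy groups \cite{Serre}.

\subsection{Summary of definitions and results}

The basic notions are given in Section~\ref{subsec:spin-systems}, and the facts about cochains are gathered in Appendix~\ref{app:cochains}.

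\begin{definition}[Definition~\ref{def:spin-system} and Lemma~\ref{lem:circuits}]
We write $Q_d$ for the abelian group of QCA on $\Z^d$, modulo tensoring with identity automorphisms and composing with finite-depth circuits.
Each site is finite-dimensional, but the dimensions need not be uniformly bounded, either for the QCA or for the ancillas.
\end{definition}

For $d\ge2$, the group $Q_d$ is Haah's Brauer group of invertible subalgebras on $\Z^{d-1}$, that is, the group of QCA modulo shifts and blending \cite{HaahISA,JY}.
Thus a QCA with nonzero class is not stably a circuit composed with a shift, and does not blend into the identity.
This identification is not used in our proofs.

\begin{theorem}[Theorem~\ref{thm:main}]
We have $Q_d\neq0$ for infinitely many $d$.
If $d_1<d_2<\cdots$ are these dimensions, then
\begin{equation}
 d_{n+1}\le4\cdot16^n\,d_1d_2\cdots d_n .
\end{equation}
\end{theorem}

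The theorem comes from two statements that conflict when only finitely many $Q_d$ are nonzero.
Let $k\ge4$ be a power of two and $\zeta=e^{2\pi i/2k}$.
Every $(2k-2)$-cycle $z$ modulo $2k$ on a finite complex $U$ defines a QCA $\alpha(z)$ on the open cone over $U$.

\begin{proposition}[Proposition~\ref{prop:comparison-scalar}]
Let $V\to U$ be a cyclic covering of even degree with generator $g$ and Euler class $c$, and let $z_V$ be the lift of $z$.
The $g$-twisted traces on the reference system over $V$ form a line, on which $\alpha(z_V)$ acts by $\zeta^{\pm\langle c^{k-1},z\rangle}$.
\end{proposition}

\begin{proposition}[Propositions~\ref{prop:double-cover} and~\ref{prop:fold}]
Let $U$ be the skeleton of $B(\Z/2k)$ in Definition~\ref{def:lens}, and suppose that $\alpha(z)$ is trivial at infinity.
Then the order of $\zeta^{2\langle c^{k-1},z\rangle}$ is bounded by the exponents of two homology groups of a skeleton of $B(\Z/2)$, with coefficients in the QCA spectrum.
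\end{proposition}

\section{Spin systems and their \texorpdfstring{$K$}{K}-theory}
\label{sec:k-theory}

In this section we recall that QCA on open cones form a homology theory whose coefficients are the groups $Q_d$.
This is in essence a theorem of \cite{JY,Ludewig}.
We include a proof, because we need a specific model in terms of germs.

\subsection{Spin systems and germs}
\label{subsec:spin-systems}

\begin{definition}
\label{def:spin-system}
A \emph{spin system} on a metric space $X$ is an algebra $\cS=\bigotimes_sM_s$, where each \emph{site} $s$ has a matrix algebra $M_s$ and a position in $X$, and each bounded set contains finitely many sites.
The elements \emph{supported in} $W\subset X$ form the subalgebra $\cS(W)$ generated by the sites in $W$.
A homomorphism between subalgebras of spin systems has \emph{bounded spread} if, for some $r$ and all $W$, it sends elements supported in $W$ to elements supported in $W^{+r}$.
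A \emph{QCA} is an automorphism of a spin system with bounded spread.
Its inverse has bounded spread, since $\cS(W)$ is the commutant of the sites outside $W$.

A \emph{family of gates} is a locally finite family of commuting unitaries whose supports have uniformly bounded diameter.
It acts by conjugation as a QCA, which is a \emph{layer} if the gates act on disjoint sets of sites.
A \emph{circuit} is a finite composite of layers.
We put
\begin{equation}
 Q_d=\varinjlim_{\cS}H_1(\Aut\cS;\Z),
\end{equation}
where $\cS$ runs over spin systems on $\Z^d$, $\Aut\cS$ is the group of QCA, and the transition maps are $\alpha\mapsto\alpha\otimes\id$.
\end{definition}

\begin{definition}
\label{def:germs}
Let $Y\subset X$ be nonempty.
The groupoid $\cG(X,Y)$ has the spin systems on $X$ as objects.
A morphism $\cS\to\cS'$, called a \emph{germ}, is represented by a homomorphism $\cS(X\setminus Y^{+r})\to\cS'$ of bounded spread whose image contains $\cS'(X\setminus Y^{+r'})$, for some $r,r'$.
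Two representatives are identified if they agree outside a bounded neighborhood of $Y$.
\end{definition}

\begin{lemma}
\label{lem:circuits}
(1) Let $a,b$ be QCA of $\cS$, or germs from $\cS$ to itself. Then
\begin{equation}
\label{eq:commutator}
 [a,b]\otimes\id\otimes\id=[\,a\otimes a^{-1}\otimes\id,\ b\otimes\id\otimes b^{-1}\,],
\end{equation}
and $a\otimes a^{-1}$ is a composite of two families of gates, or the germ of such a composite.

(2) A QCA $\alpha$ on $\Z^d$ has class $0$ in $Q_d$ if and only if $\alpha\otimes\id$ is a circuit for some choice of ancillas.
\end{lemma}
\begin{proof}
(1) The identity is checked on each factor.
Let $\mathsf s$ be the product of the swaps of the two copies of each site.
Then $a\otimes a^{-1}=\bigl((a\otimes\id)\mathsf s(a\otimes\id)^{-1}\bigr)\mathsf s$, and both factors are families of gates.
For a germ, keep only the gates far from $Y$.

(2) Every element of $PU(n)$ is a commutator, so a layer is a commutator.
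Conversely, a family of gates on $\Z^d$ is a circuit: merge the gates located at the same point, and color the points periodically.
Now apply (1).
\end{proof}

\begin{definition}
\label{def:invertible}
A subalgebra $\cB$ of a spin system $\cS$, with commutant $\cB'$, is an \emph{invertible algebra} if multiplication $\cB\otimes\cB'\to\cS$ is an isomorphism whose inverse has bounded spread.
We write $\cI(X)$ for the groupoid of invertible algebras on $X$ and isomorphisms with bounded spread in both directions.
For $Y\subset X$, we identify $\cI(Y)$ with the full subgroupoid of objects isomorphic to one supported in a bounded neighborhood of $Y$.
Let $\cI(X,Y)\subset\cI(X)$ be the full subgroupoid of objects isomorphic to the tensor product of a spin system and an object of $\cI(Y)$.
Taking germs defines a functor $\cI(X,Y)\to\cG(X,Y)$.
\end{definition}

\begin{lemma}
\label{lem:tensor-factor}
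Let $\iota:\cS\to\cB$ be a homomorphism of bounded spread from a spin system to an invertible algebra, and let $\cC$ be the commutant of its image in $\cB$.
Then $\cC$ is invertible and $\cB\cong\cS\otimes\cC$ with bounded spread.
\end{lemma}
\begin{proof}
An element $b\in\cB$ commutes with every $\iota(M_s)$ except those near its support.
The latter generate a matrix algebra, with matrix units $e_{ij}$.
Then $b=\sum e_{ij}b_{ij}$, where $b_{ij}=\sum_le_{li}be_{jl}$ lies in $\cC$ and is supported near $b$.
Multiplication $\cS\otimes\cC\to\cB$ is therefore onto.
It is injective because $\cS$ is a union of matrix algebras.
\end{proof}

All these groupoids are symmetric monoidal under $\otimes$, and the maps $\Aut(s)\to\Aut(s\otimes t)$ are injective.
For such a groupoid $\mathcal A$, let $K\mathcal A$ be the connective spectrum obtained by group completion.
We use three standard facts; see \cite[Chapter~IV, Section~4]{Weibel} and \cite{Thomason}.

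(K1) $\pi_1K\mathcal A=\varinjlim_sH_1(\Aut s;\Z)$.

(K2) The inclusion of a full cofinal monoidal subgroupoid is bijective on $\pi_nK$ for $n\ge1$ and injective on $\pi_0K$.

(K3) For a full monoidal subgroupoid $\mathcal A\subset\mathcal A'$, the cofiber of $K\mathcal A\to K\mathcal A'$ is the group completion of the classifying space of the category $\langle\mathcal A,\mathcal A'\rangle$.
This category has the objects of $\mathcal A'$, and its morphisms $s\to t$ are the isomorphism classes of pairs consisting of $a\in\mathcal A$ and an isomorphism $s\otimes a\to t$.

\begin{proposition}
\label{prop:localization}
There is a cofiber sequence of spectra
\begin{equation}
\label{eq:localization}
 K\cI(Y)\longrightarrow K\cI(X,Y)\longrightarrow K\cG(X,Y).
\end{equation}
The induced map $K\cG(X,Y)\to K\cI(X)/K\cI(Y)$ is bijective on $\pi_n$ for $n\ge1$.
\end{proposition}
\begin{proof}
A morphism in $\langle\cI(Y),\cI(X,Y)\rangle$ is an embedding as a tensor factor whose complement lies in $\cI(Y)$.
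Taking germs gives a functor from this category to $\cG(X,Y)$.
Fix a spin system $\cS$, and consider the category of pairs $(\cB,\phi)$, where $\phi$ is a germ from $\cS$ to $\cB$.

Put $\cS_r=\cS(X\setminus Y^{+r})$.
For large $r$, the germ $\phi$ is represented by an embedding $\cS_r\to\cB$.
By Lemma~\ref{lem:tensor-factor} its image is a tensor factor.
The complement commutes with everything supported far from $Y$, so it lies in $\cI(Y)$.
Thus every pair receives a morphism from $\cS_r$ for large $r$, and two parallel morphisms agree on $\cS_r$ for large $r$.
The category of pairs is therefore cofiltered, hence contractible.
Quillen's Theorem~A and (K3) give \eqref{eq:localization}.
The last assertion follows from (K2), since spin systems are cofinal in $\cI(X)$.
\end{proof}

\subsection{Open cones}

\begin{definition}
\label{def:cone}
Let $U$ be a finite simplicial complex.
Its \emph{open cone} $O(U)$ is the set of nonnegative functions on the vertices whose support is empty or a simplex.
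The zero function is the \emph{apex}.
We put
\begin{equation}
 \cG(U)=\cG(O(U),\{0\}),\qquad \cK(U)=K\cG(U).
\end{equation}
A simplicial map induces a norm-preserving Lipschitz map of cones, and hence a functor of these groupoids by moving the sites.

A simplicial covering $p:V\to U$ also induces a symmetric monoidal functor $p^!:\cG(U)\to\cG(V)$.
It places a copy of each site other than those at the apex at each preimage of its position.
Balls of a fixed radius far from the apex are evenly covered, so germs lift uniquely.
We write $\cS_V$ for $p^!\cS$.
\end{definition}

\begin{theorem}
\label{thm:homology}
There is a spectrum $E$ with $\pi_1E=0$ and $\pi_{1-d}E=Q_d$ for $d\ge1$, together with isomorphisms
\begin{equation}
 \pi_{n+1}\cK(U)\cong E_n(U)\qquad(n\ge0)
\end{equation}
that are natural for simplicial maps.
Here $E_n(U)=\pi_n(E\wedge U_+)$.
\end{theorem}
\begin{proof}
Write $F=K\cI$.
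On $X\times[0,\infty)$, let $t$ be the unit translation and $\Theta(\cB)=\bigotimes_{n\ge0}t^n\cB$.
Then $\Theta\cong\id\otimes\Theta$ as symmetric monoidal functors, so $F(X\times[0,\infty))=0$.

Call $X=Y\cup Y'$ \emph{excisive} if $Y\cap Y'\neq\emptyset$ and each $Y^{+r}\cap Y'^{+r}$ lies in a bounded neighborhood of $Y\cap Y'$.
In this case $\cG(Y',Y\cap Y')\to\cG(X,Y)$ is an equivalence.
By Proposition~\ref{prop:localization},
\begin{equation}
\label{eq:excision}
 F(Y')/F(Y\cap Y')\longrightarrow F(X)/F(Y)
\end{equation}
is bijective on $\pi_n$ for $n\ge1$.
Applied to the two halves of $X\times\R$, this gives a natural map $F(X)\to\Omega F(X\times\R)$ that is bijective on $\pi_n$ for $n\geq0$.
Put
\[
 \bK(X)=\varinjlim_n\Omega^nF(X\times\R^n),\qquad E=\bK(\pt).
\]
Then $F\to\bK$ is bijective on $\pi_n$ for $n\ge0$, the functor $\bK$ vanishes on $X\times[0,\infty)$, and \eqref{eq:excision} becomes an equivalence for $\bK$.
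By (K1) and (K2), $\pi_{1-d}E=\pi_1F(\R^d)=Q_d$, and $\pi_1E=\varinjlim H_1(PU(n);\Z)=0$.

The functor $U\mapsto\bK(O(U))/\bK(\{0\})$ vanishes on the empty complex and takes unions of subcomplexes to homotopy pushouts.
The cone over a simplex is an orthant, so the functor takes the value $\Sigma E$ on every simplex, compatibly with the map to a point.
It is therefore the homotopy colimit of its values on the simplices of $U$, which is $\Sigma E\wedge U_+$.
Proposition~\ref{prop:localization} identifies its homotopy groups in positive degrees with those of $\cK(U)$.
\end{proof}

\section{Charges}
\label{sec:charges}

A product of commutators of symmetric QCA may be trivial at infinity and still leave a charge near the apex.
In Section~\ref{subsec:relations} we show that this charge depends only on a $K$-theory class, and deduce a constraint on double coverings.
In Section~\ref{subsec:traces} we compute charges from twisted traces.

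\subsection{Relations and double coverings}
\label{subsec:relations}

\begin{definition}
\label{def:relation}
Let $g$ be an automorphism of a finite simplicial complex $Y$.
A \emph{$g$-system} over $Y$ is a spin system $\cS$ on $O(Y)$ with an isomorphism $g_*\cS\to\cS$ of bounded spread, again written $g$.
We require that every element of $\cS$ lie in a $g$-invariant matrix subalgebra.
Let $\Aut_g\cS$ be the group of QCA commuting with $g$.

If $\iota\in\Aut_g\cS$ has trivial germ, it fixes all but finitely many sites, so $\iota=\Ad w$ for a unitary $w\in\cS$.
Its \emph{charge} $\chi(\iota)\in U(1)$ is defined by
\begin{equation}
 g(w)=\chi(\iota)\,w .
\end{equation}
The charge is multiplicative and invariant under conjugation in $\Aut_g\cS$.

A \emph{relation} is a word $R=\prod_i[a_i,b_i]$ in $\Aut_g\cS$ whose value has trivial germ.
The group $\Z$ acts on $\cG(Y)$ through $g$, and a $g$-system is a homotopy fixed point.
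The germs of the $a_i,b_i$ thus give a map from a closed oriented surface to the homotopy fixed points of the classifying space of $\cG(Y)$.
With the stable framing from an embedding of the surface in $\R^3$, this defines a class
\begin{equation}
 [R]\in\pi_2\bigl(\cK(Y)^{h\Z}\bigr).
\end{equation}
\end{definition}

\begin{proposition}
\label{prop:charge}
There is a homomorphism $\chi:\pi_2(\cK(\pt)^{h\Z})\to U(1)$ such that, for every relation $R$ over any $Y$, the image of $[R]$ under $Y\to\pt$ is sent to the charge of $R$.
\end{proposition}
\begin{proof}
Moving the sites along $O(Y)\to[0,\infty)$ does not change the charge, so we may assume $Y=\pt$.
The objects of $\cI(\pt)$ are the matrix algebras.
The irreducible $*$-representations of a matrix algebra form a $U(1)$-gerbe, since the intertwiners between any two form a line.
This construction is symmetric monoidal.
It gives a map of spectra $K\cI(\pt)\to\Sigma^2HU(1)$, whose restriction to $\Aut M_n(\C)=PU(n)$ is the class of the extension $U(n)$.

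Take homotopy fixed points in \eqref{eq:localization} for $\{0\}\subset[0,\infty)$, and define $\chi$ as the composite
\[
 \pi_2\bigl(\cK(\pt)^{h\Z}\bigr)\xrightarrow{\ \partial\ }
 \pi_1\bigl(K\cI(\pt)^{h\Z}\bigr)\longrightarrow
 \pi_1\bigl((\Sigma^2HU(1))^{h\Z}\bigr)=U(1).
\]
Let the value of $R$ be $\Ad w$, with $w$ in a $g$-invariant matrix subalgebra $\cL$.
The QCA $a_i,b_i$ lift the surface with a disc removed to the middle term of \eqref{eq:localization}.
The boundary loop is the automorphism $\Ad w$ of $(\cL,g)$, tensored with the identity of the commutant of $\cL$.
Hence $\partial[R]$ is, up to a universal sign, the class of the commuting pair $(\Ad w,g)$ in $\Aut\cL$.
The extension class evaluates on this pair to the commutator of implementing unitaries, namely $(g(w)w^{-1})^{\pm1}$.
Normalizing the sign of $\chi$ finishes the proof.
\end{proof}

We also write $\chi$ for its composite with the map induced by $Y\to\pt$.

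\begin{proposition}
\label{prop:double-cover}
Let $p:V\to Y$ be a simplicial double covering of a connected finite complex, and let $g$ act on $V$ and $Y$ compatibly with $p$.
Suppose that $E_1(Y)$ is killed by $m_1$ and that the reduced group $\widetilde E_2(Y)$ is killed by $m_2$.
Then, for every $\beta\in\pi_2(\cK(Y)^{h\Z})$,
\begin{equation}
 \bigl(\chi(p^!\beta)\,\chi(\beta)^{-2}\bigr)^{m_1m_2}=1 .
\end{equation}
\end{proposition}
\begin{proof}
The fiber sequence for homotopy fixed points of $\Z$ gives an exact sequence
\[
 \pi_3\cK(Y)\longrightarrow\pi_2\bigl(\cK(Y)^{h\Z}\bigr)\longrightarrow\pi_2\cK(Y),
\]
which is natural for equivariant functors.
By Theorem~\ref{thm:homology}, its outer terms are $E_2(Y)$ and $E_1(Y)$.
Thus $m_1\beta$ comes from $E_2(Y)=E_2(v)\oplus\widetilde E_2(Y)$, where $v$ is a vertex, and $m_1m_2\beta$ comes from $\pi_3\cK(v)$.
On $\cG(v)$, the functor $p^!$ followed by the projection to a point is $\cS\mapsto\cS\otimes\cS$.
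It induces multiplication by $2$, so $\chi(p^!\beta')=\chi(\beta')^2$ for $\beta'=m_1m_2\beta$.
\end{proof}

\subsection{Twisted traces}
\label{subsec:traces}

\begin{definition}
\label{def:twisted-trace}
Let $g$ be an automorphism of an algebra.
A \emph{$g$-twisted trace} is a linear functional with $\varphi(ab)=\varphi(b\,g(a))$.
The pair $(\cS,g)$ is \emph{tame} if
\begin{equation}
\label{eq:tame}
 \cS=\cL\otimes\bigotimes_BM_B
\end{equation}
is a tensor product of $g$-invariant matrix algebras, and $g$ is implemented on each $M_B$ by a unitary of nonzero trace.
No condition is imposed on $\cL$.
\end{definition}

\begin{lemma}
\label{lem:twisted-trace}
Let $(\cS,g)$ be tame.
The $g$-twisted traces form a line, so the automorphisms $\alpha$ commuting with $g$ have a multiplicative \emph{comparison scalar} $\lambda(\alpha)\in\C^\times$, defined by
\begin{equation}
 \varphi\circ\alpha=\lambda(\alpha)\,\varphi .
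\end{equation}
If $g(w)=\chi w$ for a unitary $w\in\cS$, then $\lambda(\Ad w)=\chi$.
\end{lemma}
\begin{proof}
On a matrix algebra with $g=\Ad\mathsf u$, the twisted traces are the multiples of $\Tr(\mathsf u\,\cdot\,)$.
On each $M_B$ this functional can be normalized to take the value $1$ at the unit.
Hence a twisted trace on $\cL$ extends uniquely to every finite partial product in \eqref{eq:tame}, and so to $\cS$.
Finally, $\varphi(waw^*)=\varphi(aw^*g(w))=\chi\,\varphi(a)$.
\end{proof}

A cyclic permutation of equal tensor factors has positive trace.
Thus a system is tame if, apart from an invariant matrix factor, $g$ permutes its sites in free orbits.
This is where we use that sites are finite-dimensional and ungraded.

\section{Twists of a reference system}
\label{sec:twists}

In this section we build a spin system from Clifford algebras and twist it by cochains.
We then compute the comparison scalar of the twist.
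From now on $k=2^r\ge4$ and $\zeta=e^{2\pi i/2k}$.
Chains have coefficients in $\Z/2k$, and the cochains $u$ and $\epsilon$ have coefficients in $\Z/2$.
A simplicial complex is \emph{ordered} if the vertices of each simplex are totally ordered, compatibly with faces.
Automorphisms and coverings of ordered complexes preserve these orders.

\subsection{The reference system}

\begin{definition}
\label{def:reference}
Let $L$ be a locally finite ordered simplicial complex.
Let $\Mat(L)$ be the algebra of one qubit on each edge, with Pauli operators $X_e,Z_e$.
The eigenvalues $(-1)^{u(e)}$ of the $Z_e$ are labeled by $1$-cochains $u$, and $X_\mu$ denotes the shift $u\mapsto u+\mu$.
Let $\Cl(L)$ be the Clifford algebra on anticommuting self-adjoint unitaries $\gamma_v$, one for each vertex, and put
\begin{equation}
 \cF(L)=\Mat(L)\otimes\Cl(L).
\end{equation}
A $0$-cochain $\epsilon$ acts on $\cF(L)$ by the \emph{gauge transformation}
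\begin{equation}
 \sigma_\epsilon:\quad X_e\longmapsto X_e,\qquad
 Z_e\longmapsto(-1)^{\delta\epsilon(e)}Z_e,\qquad
 \gamma_v\longmapsto(-1)^{\epsilon(v)}\gamma_v .
\end{equation}
The \emph{reference system} $\cR(L)$ is the subalgebra fixed by all gauge transformations.
For an edge $e$ with vertices $v<w$, put $H_e=Z_e\gamma_v\gamma_w$.
\end{definition}

\begin{lemma}
\label{lem:reference}
(1) The algebra $\cR(L)$ is generated by the $X_e$ and $H_e$.
For each pair of adjacent edges, declare one to be earlier, and put
\begin{equation}
\label{eq:qubits}
 H'_e=iH_e\prod_{e'\text{ adjacent to and earlier than }e}X_{e'} .
\end{equation}
Then the pairs $(X_e,H'_e)$ are mutually commuting qubits that generate $\cR(L)$.

(2) For a subcomplex $L_0\subset L$, the algebra $\cR(L_0)$ is a tensor factor of $\cR(L)$.

(3) The elements $\hat\gamma_v=\gamma_vX_{\delta v}$ commute with $\cR(L)$, and together with $\cR(L)$ they generate $\cF(L)$.
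Here $\delta v$ is the coboundary of the indicator function of $v$.
\end{lemma}
\begin{proof}
The monomials in the $\gamma_v$, $Z_e$ and $X_e$ form a basis of eigenvectors for the gauge transformations.
A monomial is fixed exactly when its set of $\gamma_v$ is the boundary modulo $2$ of its set of $Z_e$.
This gives the generators.
We have $H_e^2=-1$.
The element $H_e$ anticommutes with $X_e$ and with $H_{e'}$ for adjacent $e'$, and commutes with the other generators.
The factors $X_{e'}$ in \eqref{eq:qubits} cancel exactly the signs between adjacent edges, which proves (1).

For (2), let the edges of $L_0$ be earlier than the others.
Then $\cR(L_0)$ is generated by the qubits of its own edges.
Part (3) is checked on the generators, using $\gamma_v=\hat\gamma_vX_{\delta v}$.
\end{proof}

Suppose that the vertices of $L$ are placed in a metric space, finitely many in each bounded set, with edges of bounded length.
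Then (1) makes $\cR(L)$ a spin system, and different choices in (1) are related with bounded spread.

\subsection{Twists}

Definition~\ref{def:cochains} provides natural cochains $f$ and $\omega$, with values in $\Z/2k$ and of degrees $2k$ and $2k-1$, such that
\begin{equation}
\label{eq:twist-equation}
 \delta\omega(u)=f(\nu),\qquad\nu=\delta u .
\end{equation}
The cocycle $f(\nu)$ represents the $r$-fold Pontryagin square of $\nu$.

\begin{definition}
\label{def:twist}
For a locally finite $(2k-1)$-cycle $\xi=\sum_\tau\xi_\tau\tau$ on $L$, let $\hat\alpha_\xi$ be the automorphism of $\cF(L)$ given by the diagonal gates
\begin{equation}
 \zeta^{\,\xi_\tau\,\omega(u)(\tau)}\in\Mat(L),
\end{equation}
one for each $(2k-1)$-simplex $\tau$.
The \emph{twist} $\alpha_\xi$ is its restriction to $\cR(L)$.
Let $\cC(L)$ be the spin system with one site $\C[\Z/2k]$ on each $2k$-simplex.
\end{definition}

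\begin{lemma}
\label{lem:twist}
(1) The automorphism $\hat\alpha_\xi$ fixes every $\hat\gamma_v$ and commutes with gauge transformations.
Hence $\alpha_\xi$ is a QCA of $\cR(L)$, and $\alpha_{\xi+\xi'}=\alpha_\xi\alpha_{\xi'}$.

(2) If $\xi$ is supported in a subcomplex $L_0$, then $\alpha_\xi$ is the twist of $\cR(L_0)$, extended by the identity on its commutant.

(3) For a locally finite $2k$-chain $\eta$, there are QCA $T$ and $C_\eta$ of $\cR(L)\otimes\cC(L)$ with
\begin{equation}
 \alpha_{\partial\eta}\otimes\id=[T,C_\eta].
\end{equation}
They are given by local formulas, and commute with the automorphisms of $L$ that preserve $\eta$.
\end{lemma}
\begin{proof}
(1) For finitely supported $\epsilon$, Lemma~\ref{lem:prism} and $\partial\xi=0$ give
$\langle\omega(u+\delta\epsilon)-\omega(u),\xi\rangle=0$.
Hence $\hat\alpha_\xi$ fixes $X_{\delta\epsilon}$.
On any finite set of qubits, a gauge transformation is conjugation by such an element, and $\hat\alpha_\xi$ acts trivially on $\Cl(L)$.

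(2) Choose the qubits as in the proof of Lemma~\ref{lem:reference}(2).
For $e\notin L_0$, the element $H'_e$ is a product of $iH_e$, of elements $X_{e'}$ with $e'\notin L_0$, and of shifts by coboundaries of vertices taken in $L_0$.
All these factors are fixed, the last ones by (1) applied to $L_0$.
The element $X_e$ is fixed as well.

(3) Let $t_\tau\in\Z/2k$ label the basis of the site at $\tau$.
Let $T$ be given by the gates $\zeta^{t_\tau}$, and $C_\eta$ by the controlled shifts
\[
 t_\tau\longmapsto t_\tau+\eta_\tau f(\delta u)(\tau).
\]
The controls are gauge invariant, so they lie in $\cR(L)$.
The commutator $[T,C_\eta]$ is given by the gates $\zeta^{\eta_\tau f(\delta u)(\tau)}$.
By \eqref{eq:twist-equation}, these define the same automorphism as the gates of $\hat\alpha_{\partial\eta}$.
\end{proof}

Although $\hat\alpha_\xi$ is given by a family of gates, the individual gates do not belong to $\cR(L)$.
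The twist therefore need not be a circuit.

\begin{definition}
\label{def:cone-twist}
Let $U$ be a finite ordered simplicial complex.
For a simplex $v_0<\dots<v_p$, the coordinates $t_i=x_{v_i}+\dots+x_{v_p}$ identify its cone with the chamber $t_0\ge\dots\ge t_p\ge0$.
The standard triangulation of $\R^{p+1}$, with vertices $\Z^{p+1}$ ordered coordinatewise, restricts to this chamber and is compatible with faces.
We obtain an ordered triangulation $L(U)$ of $O(U)$ with edges of bounded length.
Its part $L_1(U)$ of norm at most $1$ is the simplicial cone on $U$, and contains every simplex through the apex.

The cone over a chain $z$ on $U$ is a locally finite chain $\hat z$ on $L(U)$.
We orient it so that $\partial\hat z=-\widehat{\partial z}$ in positive degrees.
For a $(2k-2)$-cycle $z$, put
\begin{equation}
 \cR_U=\cR(L(U)),\qquad\alpha(z)=\alpha_{\hat z}.
\end{equation}
For a covering $V\to U$, let $z_V$ be the sum of all lifts of $z$.
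\end{definition}

These constructions are natural for subcomplexes and automorphisms.
Since they are local, the germ of $(\cR_V,\alpha(z_V))$ is the lift of the germ of $(\cR_U,\alpha(z))$.

\subsection{The comparison scalar}

\begin{proposition}
\label{prop:comparison-scalar}
Let $V\to U$ be a regular covering of finite ordered complexes, whose deck group is cyclic of even order $n$ with generator $g$.
Let $c\in H^2(U;\Z)$ be the Euler class of the circle bundle given by the mapping torus of $g$.
Then $(\cR_V,g)$ is tame, and for every $(2k-2)$-cycle $z$ on $U$,
\begin{equation}
\label{eq:comparison-scalar}
 \lambda(\alpha(z_V))=\zeta^{\pm\langle c^{k-1},z\rangle},
\end{equation}
with a sign that depends only on $k$.
\end{proposition}
\begin{proof}
Write $L=L(V)$ and $L_1=L_1(V)$.
In Lemma~\ref{lem:reference}(1), let the edges of $L_1$ be earliest, and lift the remaining choices from $L(U)$.
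Then $g$ preserves $\cR(L_1)$ and permutes the other qubits in free orbits.
So $(\cR_V,g)$ is tame.

We construct its twisted trace inside $\cF(L)$.
Let $\epsilon$ vanish at the apex and take the value $1$ on exactly one vertex of every other orbit.
Put $\hat g=\sigma_\epsilon\circ g$.
This automorphism preserves $\Mat(L)$ and $\Cl(L)$, restricts to $g$ on $\cR_V$, and commutes with $\hat\alpha=\hat\alpha_{\hat z_V}$.

On the span of a free orbit of generators $\gamma_v$, it acts by an orthogonal matrix with characteristic polynomial $t^n+1$.
Since $n$ is even, this matrix is a product of rotations in orthogonal planes by angles $\theta\neq\pi$.
It is implemented by a product of even elements $\cos(\theta/2)+\sin(\theta/2)\gamma\gamma'$, which has nonzero trace.
Inserting these elements into the canonical trace and normalizing gives a $\hat g$-twisted trace $\varphi_{\Cl}$ on $\Cl(L)$ with $\varphi_{\Cl}(1)=1$.

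On $\Mat(L)$, the automorphism $\hat g$ comes from the permutation
\[
 \rho(u)=(g^{-1})^*u+\delta\epsilon
\]
of the basis.
On an orbit of edges not containing the apex, the values of $\delta\epsilon$ sum to $1+1=0$, so $\rho$ has a fixed point there.
Thus $(\Mat(L),\hat g)$ is tame, with $\cL=\Mat(L_1)$.
Let $\varphi_{\Mat}$ be a nonzero twisted trace, and write $\varphi_{\Mat}\circ\hat\alpha=\lambda\,\varphi_{\Mat}$.

The functional $\varphi=\varphi_{\Mat}\otimes\varphi_{\Cl}$ is a nonzero $\hat g$-twisted trace on $\cF(L)$.
By Lemma~\ref{lem:reference}(3), there is a monomial $b$ in the $\hat\gamma_v$ such that $a\mapsto\varphi(ab)$ is nonzero on $\cR_V$.
This functional is a $g$-twisted trace, since $b$ commutes with $\cR_V$.
As $\hat\alpha$ fixes $b$, we conclude that $\lambda(\alpha(z_V))=\lambda$.

To compute $\lambda$, choose a cochain $u$ on $L_1$ with $\rho(u)=u$ on the base $V$ of the cone.
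The matrix unit $|u\rangle\langle\rho(u)|\in\Mat(L_1)$ has nonzero twisted trace.
It commutes with all gates of $\hat\alpha$ except those on simplices through the apex.
Hence
\[
 \lambda=\zeta^{\langle\omega(u)-\omega(\rho(u)),\,\xi\rangle},
\]
where $\xi$ is the part of $\hat z_V$ in $L_1$, so that $\partial\xi=z_V$.
Put $u'=(g^{-1})^*u$.
Since $\xi$ is $g$-invariant, $\langle\omega(u),\xi\rangle=\langle\omega(u'),\xi\rangle$.
By Lemma~\ref{lem:prism}, the exponent is therefore
\[
 \langle\omega(u')-\omega(u'+\delta\epsilon),\xi\rangle
 =\pm\langle\omega(\overline{u'}),z_V\times\Delta^1\rangle .
\]
On $V$ we have $u'+\delta\epsilon=g^*u'$, and Lemma~\ref{lem:thom} gives \eqref{eq:comparison-scalar}.
\end{proof}

\section{Nontriviality in infinitely many dimensions}
\label{sec:main}

We apply the preceding results to a skeleton of the classifying space of $\Z/2k$.
In Section~\ref{subsec:fold} we turn a trivial twist into a relation on a double covering.
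In Section~\ref{subsec:conclusion} we show that a shortage of nonzero groups $Q_d$ produces a trivial twist whose comparison scalar has too large an order.

\begin{definition}
\label{def:lens}
Let $G=\Z/2k$, with generator $g$.
Let $\tU$ be the second barycentric subdivision of the join of $2k$ copies of $G$, with its barycentric ordering.
It has dimension $2k-1$ and is $(2k-2)$-connected, and $G$ acts freely on it.
Put
\begin{equation}
 Y=\tU/\langle g^k\rangle,\qquad U=\tU/G .
\end{equation}
These are ordered simplicial complexes, and the maps $\tU\xrightarrow{\,p\,}Y\to U$ are coverings.
Let $c\in H^2(U;\Z)$ be the Euler class of $(\tU,g)$, as in Proposition~\ref{prop:comparison-scalar}.
Let $\psi$ be the automorphism of $U$ induced by multiplication by $3$ on each copy of $G$.
\end{definition}

In degrees at most $2k-2$, the complexes $U$ and $Y$ have the homology of the groups $G$ and $\Z/2$.
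The class $c$ generates $H^2(G;\Z)$, and $\psi^*c=3c$.
The mapping torus for $(Y,g)$ is the quotient of that for $(\tU,g)$ by the subgroup of order two of the circle, so its Euler class is $2c$.

\subsection{Folding a double covering}
\label{subsec:fold}

\begin{proposition}
\label{prop:fold}
Let $z$ be a $(2k-2)$-cycle on $U$ such that the germ of $\alpha(z)$ has class $0$ in $\pi_1\cK(U)$.
Then there is a class $\beta\in\pi_2(\cK(Y)^{h\Z})$ with
\begin{equation}
 \chi(\beta)=\zeta^{\pm\langle c^{k-1},z\rangle},\qquad\chi(p^!\beta)=1 .
\end{equation}
\end{proposition}
\begin{proof}
By (K1), there is a spin system $\cP$ on $O(U)$ such that the germ of $\alpha(z)\otimes\id_{\cP}$ is a product of commutators $\prod_i[a_i,b_i]$.
By Lemma~\ref{lem:circuits}(1), after enlarging $\cP$ we may assume that the $a_i,b_i$ are composites of families of gates, all far from the apex.
These gates lift to any covering $V\to U$, and define QCA of $\cR_V\otimes\cP_V$ that commute with deck transformations.
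Let $R_V$ be the resulting product of commutators.
Then
\begin{equation}
\label{eq:lifted-decomposition}
 \alpha(z_V)\otimes\id=\iota_V\,R_V,
\end{equation}
where $\iota_V$ has trivial germ.

We use three coverings: $Y$, $\tU$, and $W=\tU\times_Y\tU$.
As a $G$-complex, $W$ is the disjoint union of two copies of $\tU$.
In each case $\cR_V\otimes\cP_V$ is tame for $g$.
The scalar $\lambda$ is trivial on commutators, so Lemma~\ref{lem:twisted-trace} gives $\chi(\iota_V)=\lambda(\alpha(z_V))$.
Put $\Lambda=\lambda(\alpha(z_{\tU}))=\zeta^{\pm\langle c^{k-1},z\rangle}$.
Apply Proposition~\ref{prop:comparison-scalar} to $Y\to U$, to $\tU\to U$, and to $W\to U\sqcup U$.
Since $2k$ divides $2^{k-1}$, we obtain
\begin{equation}
\label{eq:three-charges}
 \chi(\iota_Y)=1,\qquad\chi(\iota_{\tU})=\Lambda,\qquad\chi(\iota_W)=\Lambda^2 .
\end{equation}

Let $M$ be the simplicial mapping cylinder of $p$.
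Its simplices are the faces of
\[
 (v_0,\dots,v_i,p(v_i),\dots,p(v_m)),
\]
where $v_0<\dots<v_m$ is a simplex of $\tU$.
It is an ordered $G$-complex containing $\tU$ and $Y$, with an equivariant retraction onto $Y$.
The prism over $z_{\tU}$ is a $G$-invariant chain $w$ with
$\partial w=p_*z_{\tU}-z_{\tU}=2z_Y-z_{\tU}$.
Consider the $g$-system
\[
 \cS=\cR_M\otimes\cC(L(M))\otimes\cP_{\tU}\otimes\cP_Y,
\]
placed over $Y$ by the retraction.
By Lemma~\ref{lem:reference}(2), both $\cR_{\tU}\otimes\cP_{\tU}$ and $\cR_Y\otimes\cP_Y$ are $g$-invariant tensor factors of $\cS$.
Extend their automorphisms by the identity.
Lemma~\ref{lem:twist} gives the equality
\begin{equation}
\label{eq:fold}
 \alpha(z_{\tU})=\alpha(z_Y)^2\,[T,C_{\hat w}]
\end{equation}
in $\Aut_g\cS$.
This is an equality of automorphisms, including near the apex.
By \eqref{eq:lifted-decomposition} and \eqref{eq:fold},
\[
 R=R_{\tU}^{-1}\,R_Y^2\,[T,C_{\hat w}]
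\]
is a relation with charge $\chi(\iota_{\tU})\chi(\iota_Y)^{-2}=\Lambda$.
Put $\beta=[R]$.

Now let $M'=M\times_Y\tU$, a double covering of $M$ that contains $W$ and $\tU$, and let $w'$ be the lift of $w$.
The same construction on the $g$-system
\[
 \cS'=\cR_{M'}\otimes\cC(L(M'))\otimes\cP_W\otimes\cP_{\tU}
\]
over $\tU$ gives a relation $R'=R_W^{-1}R_{\tU}^2[T,C_{\hat w'}]$.
By \eqref{eq:three-charges}, its charge is $\chi(\iota_W)\chi(\iota_{\tU})^{-2}=1$.
The germs of $\cS'$ and of the letters of $R'$ are the lifts of those of $\cS$ and $R$, so $[R']=p^!\beta$.
Proposition~\ref{prop:charge} finishes the proof.
\end{proof}

\subsection{The main theorem}
\label{subsec:conclusion}

\begin{lemma}
\label{lem:few-dimensions}
Suppose that the dimensions $1\le d\le2k$ with $Q_d\ne0$ are exactly $d_1,\dots,d_n$, and that each is at most $2k-3$.

(1) The groups $E_1(Y)$ and $\widetilde E_2(Y)$ are killed by $2^n$.

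(2) There is a $(2k-2)$-cycle $z$ on $U$ such that $\alpha(z)$ has class $0$ in $\pi_1\cK(U)$, and $\langle c^{k-1},z\rangle$ is represented by a nonzero integer whose $2$-part is at most $4^nd_1\cdots d_n$.
\end{lemma}
\begin{proof}
We use Theorem~\ref{thm:homology} and the Atiyah--Hirzebruch spectral sequence.
Recall that $\pi_1E=0$ and $\dim Y=\dim U=2k-1$.

(1) The group $E_1(Y)$ has a filtration whose $n$ possibly nonzero quotients are subquotients of $H_{d_i}(Y;Q_{d_i})$.
The same holds for $\widetilde E_2(Y)$, with the groups $H_{d_i+1}(Y;Q_{d_i})$.
All these are homology groups of $\Z/2$ in positive degree, so they are killed by $2$.

(2) The group $\pi_1\cK(U)=E_0(U)$ has a $\psi$-invariant filtration whose possibly nonzero quotients are subquotients of $H_{d_i-1}(G;Q_{d_i})$.
Multiplication by $3$ on $G$ acts on $H_j(G;A)$ by $3^{\lceil j/2\rceil}$, for every abelian group $A$.
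Hence $E_0(U)$ is killed by
\[
 \Psi=\prod_{i=1}^n\bigl(\psi_*-3^{\lfloor d_i/2\rfloor}\bigr).
\]
The class $c^{k-1}$ generates $H^{2k-2}(U;\Z/2k)\cong\Z/2k$, so there is a cycle $z_0$ with $\langle c^{k-1},z_0\rangle=1$.
Put $z=\Psi z_0$.
The class of $\alpha(z)$ is additive in $z$ and natural for the automorphism $\psi$, so it equals $\Psi[\alpha(z_0)]=0$.

Since $3^k\equiv1\pmod{2k}$,
\[
 \langle c^{k-1},z\rangle
 =\prod_{i=1}^n\bigl(3^{k-1}-3^{\lfloor d_i/2\rfloor}\bigr)
 =3^{n(k-1)}\prod_{i=1}^n\bigl(1-3^{s_i}\bigr)\quad\text{in }\Z/2k,
\]
where $s_i=\lfloor d_i/2\rfloor+1\le d_i$.
The $2$-part of $3^s-1$ is $2$ for odd $s$, and four times the $2$-part of $s$ for even $s$.
In both cases it is at most $4s$.
\end{proof}

\begin{theorem}
\label{thm:main}
We have $Q_d\ne0$ for infinitely many $d$.
If $d_1<d_2<\cdots$ are these dimensions, then for every $n\ge1$,
\begin{equation}
\label{eq:gap}
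 d_{n+1}\le4\cdot16^n\,d_1d_2\cdots d_n .
\end{equation}
\end{theorem}
\begin{proof}
We have $Q_1\neq0$ by \cite{GNVW}.
Let $d_1<\dots<d_n$ be the $n$ smallest dimensions with $Q_d\neq0$, and put $\Pi=16^nd_1\cdots d_n$.
Let $k$ be the smallest power of two greater than $\Pi$, so that $2k\le4\Pi$.
It suffices to find one more dimension $d\le2k$ with $Q_d\ne0$.

Suppose there is none.
Then Lemma~\ref{lem:few-dimensions} applies, and we take $z$ as in part (2).
Let $\beta$ be the class given by Proposition~\ref{prop:fold}.
Proposition~\ref{prop:double-cover}, with $m_1=m_2=2^n$, gives
\[
 2\cdot4^n\,\langle c^{k-1},z\rangle=0\quad\text{in }\Z/2k .
\]
Comparing $2$-parts yields $k\le4^n\cdot4^nd_1\cdots d_n=\Pi$, a contradiction.
\end{proof}

\begin{remark}
With $d_1=1$, the inequality \eqref{eq:gap} gives $d_n\le2^{2^{n+2}}$.
Thus the number of dimensions $d\le x$ with $Q_d\ne0$ is at least $\log_2\log_2x-3$.
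\end{remark}

\begin{remark}
The proof does not identify the dimensions.
In particular, it does not decide whether the twist of the flat lattice $\Z^{2k-1}$ is itself nontrivial, although the conjecture of \cite{FHH} suggests that it is.
If that twist is trivial, the argument locates nonzero classes among the obstructions in lower dimensions.
For the same reason, it does not show that the nontrivial QCA can be chosen translation invariant, or with uniformly bounded site dimensions.
\end{remark}

\begin{remark}
The Clifford algebra is essential.
The gates of Definition~\ref{def:twist} act on $\Mat(L)$ as a circuit, with comparison scalar $1$ for the plain deck transformation.
On $\cR(L)$, the twisted trace requires the additional gauge transformation $\sigma_\epsilon$, which has holonomy $-1$ around each orbit.
The Pontryagin squares convert this sign into a root of unity of order $2k$.
\end{remark}

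\appendix
\section{Cochains}
\label{app:cochains}

We use normalized chains and cochains on simplicial sets, and regard ordered complexes as simplicial sets.
The sign in each formula below depends only on $k$.

The Pontryagin square is a natural operation
$H^{2m}(-;\Z/2^s)\to H^{4m}(-;\Z/2^{s+1})$
that sends the reduction of an integral class $x$ to the reduction of $x^2$ \cite{Thomas}.
Its $r$-fold iterate is an operation
\begin{equation}
\label{eq:pontryagin}
 P:H^2(-;\Z/2)\longrightarrow H^{2k}(-;\Z/2k),\qquad
 P(x\bmod2)=x^k\bmod2k .
\end{equation}

\begin{definition}
\label{def:cochains}
Let $\mathsf Z_n=Z^2(\Delta^n;\Z/2)$ and $\mathsf C_n=C^1(\Delta^n;\Z/2)$.
The simplicial set $\mathsf Z$ is a $K(\Z/2,2)$, the simplicial set $\mathsf C$ is contractible, and the coboundary defines a map $\mathsf C\to\mathsf Z$.
Choose a cocycle $f\in Z^{2k}(\mathsf Z;\Z/2k)$ representing $P$.
Choose a cochain $\omega\in C^{2k-1}(\mathsf C;\Z/2k)$ whose coboundary is the pullback of $f$.
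A $2$-cocycle $\nu$ and a $1$-cochain $u$ on a simplicial set are maps to $\mathsf Z$ and $\mathsf C$.
We write $f(\nu)$ and $\omega(u)$ for the pullbacks; they satisfy \eqref{eq:twist-equation}.

Given $u$ and a $0$-cochain $\epsilon$ on $L$, put
\begin{equation}
 \overline u=\pr^*u+\delta\overline\epsilon\quad\text{on }L\times\Delta^1,
\end{equation}
where $\overline\epsilon$ is $0$ on $L\times\{0\}$ and $\epsilon$ on $L\times\{1\}$.
\end{definition}

\begin{lemma}
\label{lem:prism}
For a finite $(2k-1)$-chain $\xi$,
\begin{equation}
\label{eq:prism}
 \langle\omega(u+\delta\epsilon)-\omega(u),\xi\rangle
 =\pm\langle\omega(\overline u),\partial\xi\times\Delta^1\rangle .
\end{equation}
Simplices on which $\epsilon$ vanishes contribute to neither side.
In particular, the formula also holds for locally finite $\xi$ when $\epsilon$ is finitely supported.
\end{lemma}
\begin{proof}
The projection sends the simplices of a prism to degenerate simplices.
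Since $\delta\omega(\overline u)=\pr^*f(\delta u)$, the cochain $\omega(\overline u)$ vanishes on $\partial(\xi\times\Delta^1)$, which gives \eqref{eq:prism}.
Where $\epsilon=0$ we have $\omega(\overline u)=\pr^*\omega(u)$, which vanishes on prisms for the same reason.
\end{proof}

\begin{lemma}
\label{lem:thom}
Let $V\to U$, $g$, $c$ and $z$ be as in Proposition~\ref{prop:comparison-scalar}.
Suppose that $\epsilon$ takes the value $1$ on exactly one vertex of each orbit in $V$, and that $u+\delta\epsilon=g^*u$.
Then
\begin{equation}
 \langle\omega(\overline u),z_V\times\Delta^1\rangle=\pm\langle c^{k-1},z\rangle .
\end{equation}
\end{lemma}
\begin{proof}
The cochain $\overline u$ descends to the mapping torus $S=V\times\Delta^1/((x,1)\sim(gx,0))$.
The cocycle $\delta u$ is invariant, so it descends to a cocycle $\nu$ on $U$.
For the circle bundle $q:S\to U$, we have $\delta\overline u=q^*\nu$.
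Thus $(\overline u,\nu)$ is a map from $q$ to $\mathsf C\to\mathsf Z$.

Pass to mapping cones.
The cone of $q$ is the Thom space of the associated disc bundle, and the cone of $\mathsf C\to\mathsf Z$ is equivalent to $\mathsf Z$.
We obtain a class $t$ in the second cohomology of the Thom space with coefficients in $\Z/2$, and $P(t)$ is represented, up to sign, by the pair $(f(\nu),\omega(\overline u))$.
On the fiber over a vertex, $t$ evaluates to the sum of $\overline u$ around the circle.
This is the sum of $\epsilon$ over an orbit, which is $1$.
Hence $t$ is the reduction of the integral Thom class $\vartheta$, and \eqref{eq:pontryagin} gives
\[
 P(t)=\vartheta^k=\vartheta\smile c^{k-1}\bmod2k .
\]
The cycle $z_V\times\Delta^1$ in $S$ is the preimage of $z$ under $q$, and its pushforward to $U$ is degenerate.
The cone over it is thus a cycle in the Thom space, which corresponds to $\pm z$ under the Thom isomorphism.
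Evaluating $P(t)$ on this cycle proves the formula.
\end{proof}

\end{document}
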